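\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}\newcommand{\A}{\mathbf A}
\newcommand{\Qb}{\overline{\mathbf Q}_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathscr L}\newcommand{\sR}{\mathscr R}
\newcommand{\sD}{\mathscr D}\newcommand{\sT}{\mathscr T}
\newcommand{\fm}{\mathfrak m}\newcommand{\fh}{\mathfrak h}
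\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\bT}{\mathbf T}\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}\newcommand{\II}{\mathbb I}
\newcommand{\bchi}{\boldsymbol\chi}\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\Sb}{\overline\Sigma_p}\newcommand{\wb}{{\bar w}}
\newcommand{\rH}{\mathrm H}
\newcommand{\ps}[1]{[\![#1]\!]}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\length}{length}

\title[Katz $p$-adic $L$-functions at trivial zeros]{The leading term formula of Katz $p$-adic $L$-functions for CM fields at trivial zeros}
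\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Chida and Hsieh proved a Gross-type formula for the first derivative of the Katz $p$-adic $L$-function of a ring class character of an imaginary quadratic field. We treat CM fields of any degree and trivial zeros of any order. We first show unconditionally that the order of vanishing is at least the predicted one. We then assume the $\Sigma$-Leopoldt conjecture for the character, which is needed to define the $\sL$-invariant, and prove the leading term formula in every direction. This is done for all ray class characters when $p$ lies outside an explicit finite set, and for ring class characters at every odd ordinary prime, with at most one quadratic character excepted. For imaginary quadratic fields we obtain the conjecture of Chida and Hsieh in full.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
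In \cite{CH}, Chida and Hsieh used congruences between CM and non-CM modular forms to compute the derivative of the Katz $p$-adic $L$-function of an imaginary quadratic field at a trivial zero, for ring class characters of conductor prime to the discriminant. Their theorem is a counterpart of the conjecture of Gross for totally real fields \cite{DDP,DKV}. Here we extend it to CM fields of any degree, to trivial zeros of any order, and to general ray class characters.

Let $F$ be a totally real field of degree $d$ and discriminant $D_F$. Let $K/F$ be a totally imaginary quadratic extension, with complex conjugation $c$ and relative class number $h_K^-$. Fix an odd prime $p$ and an isomorphism $\iota:\C\simeq\Qb$. Let $\Sigma$ be a $p$-ordinary CM type of $K$: the set $\Sigma_p$ of primes induced by $\iota\circ\Sigma$ is disjoint from its conjugate $\Sb$. Let $K_\infty$ be the compositum of the cyclotomic $\Z_p$-extension and the anticyclotomic $\Z_p^d$-extension of $K$, and put $\Gamma=\Gal(K_\infty/K)=\Gamma^+\times\Gamma^-$.

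Let $\chi$ be a ray class character of $K$ of conductor $\ff$ prime to $p$, and let $H$ be the field it cuts out. The Katz $p$-adic $L$-function \cite{Ka,HT1} is an element $\cL_\Sigma(\chi)\in\cW\ps\Gamma$, where $\cW$ is finite over $W(\overline{\mathbb F}_p)$. For $\eta\in\Hom(\Gamma,\Qb)$ and $s$ near $0$, let $L_\Sigma(s,\chi,\eta)$ be its value at the character $\exp(s\eta)$. The cyclotomic $p$-adic $L$-function corresponds to the logarithm $\eta_{\rm cyc}$ of the cyclotomic character. The interpolation formula contains an Euler factor at each prime of $\Sb$, and those which vanish at $\chi$ are indexed by
\[V=\{v\in\Sb\mid\chi(v)=1\},\qquad r=\#V.\]
Since $\chi$ is outside the range of interpolation, it does not follow formally that $\cL_\Sigma(\chi)$ has a zero there. Our first result is the expected lower bound; see \cite[\S1.5]{HT2}, \cite[Conjecture 4.3]{BS1} and \cite[Conjecture 1]{BH}.

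\begin{thma}
For all $K,p,\Sigma,\chi$ as above and all $\eta$,
\[\ord_{s=0}L_\Sigma(s,\chi,\eta)\geq r-\dim\rH^0(K,\chi).\]
\end{thma}

Suppose now that $\chi\neq\one$. Let $\eta_\Sigma$ be the logarithm of the $p$-adic avatar of a Hecke character of infinity type $\Sigma$. It is unramified at each $v\in\Sb$, and $\eta_\Sigma(\Fr_v)\ne0$. By Theorem A, the \emph{improved} $p$-adic $L$-function
\[\cL^*_\Sigma(s,\chi)=L_\Sigma(s,\chi,\eta_\Sigma)\prod_{v\in\Sb}\bigl(1-\chi(v)\exp(s\eta_\Sigma(\Fr_v))\bigr)^{-1}\]
is analytic at $s=0$.

We recall the $\sL$-invariant of \cite{BS1}. Let $\log_\Sigma$ send $x\in H^\times$ to $(\log_p\iota\sigma(x))_\sigma$, where $\sigma$ runs over the embeddings of $H$ that extend elements of $\Sigma$. The $\Sigma$-Leopoldt conjecture for $\chi$ is the statement
\begin{equation}\label{Leo}\tag{Leo}
\log_\Sigma\text{ is injective on the $\chi$-eigenspace of }\cO_H^\times\otimes\Qb.
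\end{equation}
By the Baker--Brumer theorem it holds if $H$ is abelian over an imaginary quadratic subfield of $K$ from which $\Sigma$ is induced, and so in particular if $F=\Q$. Let $U_\chi$ be the kernel of $\log_\Sigma$ on the $\chi$-eigenspace of the $\Sb$-units of $H$. For $v\in V$, choose a prime of $H$ above $v$; this embeds $H$ in $K_v$. Under \eqref{Leo} the valuations at $V$ map $U_\chi$ isomorphically onto $\Qb^V$. For a basis $u_1,\dots,u_r$ of $U_\chi$ put
\[\sR(\eta)=\det\bigl(\eta(\rec_vu_j)\bigr)_{v,j},\qquad
\sL(\chi,\eta)=(-1)^r\frac{\sR(\eta)}{\det(\ord_vu_j)_{v,j}}.\]
The following is what the formulas proposed in \cite{BS1,BH} predict when $\cL_\Sigma^*(0,\chi)$ is left unevaluated.

\begin{conj}\label{conj}
Suppose that $\chi\ne\one$ satisfies \eqref{Leo}. Then $\cL^*_\Sigma(0,\chi)\neq0$, and for every $\eta\in\Hom(\Gamma,\Qb)$,
\begin{equation}\label{E:main}
\frac{L_\Sigma(s,\chi,\eta)}{s^r}\Big|_{s=0}=\sL(\chi,\eta)\cdot\cL^*_\Sigma(0,\chi)\prod_{v\in\Sb\smallsetminus V}(1-\chi(v)).
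\end{equation}
\end{conj}

For $F=\Q$, B\"uy\"ukboduk and Sakamoto \cite{BS1} proved this when $p$ divides neither the class number nor the order of $\chi$, and \cite{CH} treats the ring class characters mentioned above. For $d>1$, the results of \cite{BS1,BS2} depend on the Rubin--Stark conjecture or on the main conjecture. The closest earlier work is that of Betina and Hsieh \cite{BH}. Besides \eqref{Leo}, they assume Leopoldt's conjecture for $F$, condition (ii) below, and that $\chi$ is unramified at the primes ramified in $K/F$. They show that $\cL_\Sigma^*(0,\chi)$ is finite and non-zero. For ring class characters they prove \eqref{E:main} in one anticyclotomic direction and compute the first cyclotomic derivative. This left the cyclotomic formula open for $r\geq2$, and for characters which are not ring class characters even when $r=1$.

\begin{thmb}
Conjecture \ref{conj} holds in each of the following cases.
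\begin{itemize}
\item[(i)] $F=\Q$.
\item[(ii)] $p\nmid 6\,D_F\,h_K^-\,[H:K]$.
\item[(iii)] $\chi$ is a ring class character, i.e.\ trivial on $\A_F^\times$, and $H\not\subset K(\mu_p)$.
\end{itemize}
\end{thmb}

The last condition in (iii) excludes at most one non-trivial character, which is quadratic, and none if $p\nmid D_F$. In all three cases, granting \eqref{Leo}, the $(d+1)$-variable function $\cL_\Sigma(\chi)$ vanishes to order exactly $r$, as Hida and Tilouine asked. Its cyclotomic restriction has order $r$ if and only if $\sL(\chi,\eta_{\rm cyc})\neq0$. Case (i) and the $p$-adic Kronecker limit formula give the following.

\begin{corc}
Conjecture 1 of \cite{CH} is true. That is, let $K$ be imaginary quadratic, $\Sigma_p=\{\fp\}$, and let $\chi\ne\one$ be any ray class character with $\chi(\bar\fp)=1$. With the normalization of \cite{CH},
\[\frac{L_\Sigma(s,\chi,\eta_{\rm cyc})}{s}\Big|_{s=0}=\frac{-1}{12w_\ff}\Bigl(1-\frac{\chi(\fp)^{-1}}p\Bigr)\log_\fp\mathfrak e_\chi\cdot\sL(\chi,\eta_{\rm cyc}),\]
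where $\mathfrak e_\chi$ is the $\chi$-component of Robert's unit and $w_\ff$ is the number of units of $K$ congruent to $1$ modulo $\ff$.
\end{corc}

Case (i) should also be accessible by combining \cite{BS1} with the theorem of Bullach and Hofer \cite{BuH} on elliptic units. The main content of this paper concerns $d>1$.

We do not prove Conjecture \ref{conj} in full. What remains is the case where $d>1$, $p$ is one of the finitely many primes excluded in (ii), and $\chi$ is not as in (iii). Corollary \ref{C:general} gives a partial result there. We also do not address the non-vanishing of the cyclotomic $\sL$-invariant, or the expression of $\cL^*_\Sigma(0,\chi)$ in terms of units when $d>1$. We now outline the proofs.

\subsection*{Improved measures}
We show that the Euler factors at the primes of $\Sb$ can be removed from the Katz measure one prime at a time. In \cite{BH} they are removed all together, along $\eta_\Sigma$. An auxiliary split prime kills the constant term of the Eisenstein series, so Leopoldt's conjecture plays no role. Theorem A then follows by an inclusion--exclusion argument familiar from the theory of Stickelberger elements (cf.\ \cite{Da}).

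\subsection*{Comparison with a determinant}
A Selmer complex gives an element $\sD\in\cW\ps\Gamma$ with leading term $\sR$; this is close to \cite{BS2}. Since both $\sD$ and $\cL_\Sigma(\chi)$ vanish to order at least $r$, a divisibility between them in \emph{either} direction yields \eqref{E:main}. In case (i) elliptic units supply one divisibility \cite{Ru}. In case (ii) a theorem of Hsieh \cite{Hs,BHTY} supplies the other.

\subsection*{CM congruences with auxiliary primes}
In case (iii) we prove the required divisibility by the method of CM congruences of Hida and Tilouine \cite{HT1,HT2}. That method sees only anticyclotomic directions. However, the improved measures show that the leading term depends only on the restrictions of $\eta$ to the groups $K_v^\times$, $v\in V$. After $r$ tamely ramified variables are added, all such restrictions come from anticyclotomic directions. We create these variables by patching \cite{TW}, with an ultrafilter as in \cite{Sc}, and we use modular forms with group ring coefficients as in \cite{DK}.

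\subsection*{Notation and conventions}
Reciprocity maps send uniformizers $\varpi_v$ to geometric Frobenius elements $\Fr_v$. We identify $\C$ with $\Qb$ by $\iota$. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and $\cW$ its completed maximal unramified extension. If a prime $v$ of $F$ splits in $K$ we write $v=w\wb$, with $w\in\Sigma_p$ if $v\mid p$.

A Hecke character $\lambda$ of $K$ has \emph{type} $(k,j)$ if $\lambda_\infty(z)=\prod_{\sigma\in\Sigma}z_\sigma^{k+j_\sigma}\bar z_\sigma^{-j_\sigma}$. It is \emph{critical} if $j_\sigma\geq0$ and $k+j_\sigma\geq1$ for all $\sigma$. Its $p$-adic avatar is $\widehat\lambda$. We write $L^T(s,\lambda)$ for the Euler product over the finite primes outside $T$, and $\gamma(s,\xi)=\epsilon(s,\xi)L(1-s,\xi^{-1})/L(s,\xi)$ for a local character $\xi$.

Fix an everywhere unramified character $\lambda_\Sigma$ of type $(k,0)$, $k\geq3$, whose avatar factors through $\Gamma$. It exists if $k$ is sufficiently divisible, and $\eta_\Sigma=k^{-1}\log_p\widehat\lambda_\Sigma$. For $v\in\Sb$, the $p$-adic unit $\lambda_\Sigma(v)$ has complex absolute value $\mathrm Nv^{-k/2}$. This is why $\eta_\Sigma(\Fr_v)\neq0$.

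For $\Delta\simeq\Z_p^m$, the substitution $[\gamma]\mapsto\exp\eta(\gamma)$ expands an element of $\cW\ps\Delta$ as a power series in $\eta\in\Hom(\Delta,\Qb)$. \emph{Order} and \emph{leading term} refer to this series, and elements of $\Delta\otimes\Q$ are regarded as linear forms in $\eta$. The augmentation ideal is always denoted by $P$. The localization at $P$ is a regular local ring in which $p$ is invertible.

\section{Improved Katz measures}
\subsection{The Katz measure}
Let $T\supset\Sigma_p$ be a finite set of primes of $K$, and let $G_T$ be the Galois group of the maximal abelian extension of $K$ unramified outside $T$. For $\lambda$ unramified outside $T$ put
\[\cK_T(\lambda)=L^T(0,\lambda)\prod_{w\in\Sigma_p}\gamma(0,\lambda_w)^{-1}.\]
We use additive characters of conductor $\cO_w$. Another choice multiplies $\cK_T(\lambda)$ by a constant depending on the type and by the value of $\widehat\lambda$ at a fixed element. After such a renormalization, the interpolation theorem reads as follows.

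\begin{thm}[{\cite[(5.3.0)]{Ka}, \cite[Theorem II]{HT1}, \cite[\S5]{KS}}]\label{T:Katz}
Suppose that $T$ contains all primes above $p$. There is a bounded measure $\mu_T$ on $G_T$ such that $\int\widehat\lambda\,d\mu_T=C_{k,j}\,\cK_T(\lambda)$ for every critical $\lambda$ of type $(k,j)$ unramified outside $T$. The non-zero constant $C_{k,j}$, which collects periods and Gamma factors, does not depend on $T$.
\end{thm}

Let $\bchi:G_K\to\cO\ps\Gamma^\times$ be the character $\sigma\mapsto\chi(\sigma)[\sigma]$. If $T$ is the set of prime factors of $\ff p$, then $\cL_\Sigma(\chi)$ is $\int\bchi\,d\mu_T$ up to a non-zero constant and an element of $\Gamma$. These factors do not affect Theorems A and B.

\subsection{Removing Euler factors at $\Sb$}
\begin{prop}\label{P:improved}
There is a constant $C\neq0$ with the following property. Let $T\supset\Sigma_p$, and suppose that $T\smallsetminus\Sigma_p$ contains a prime $u_0$ split over $F$. Then there is $\theta_T\in\cW\ps{G_T}$ with $\widehat\lambda(\theta_T)=C\,\cK_T(\lambda)$ for all $\lambda=\lambda_\Sigma\nu$, where $\nu$ is a finite order character of $G_T$.
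\end{prop}
\begin{proof}
We follow Katz's construction with different local data. Fix a finite quotient $G$ of $G_T$ and let $\nu$ run over its characters. Define a Schwartz function $\Phi_\nu=\otimes_u\Phi_u$ on the finite adeles of $K$ by
\[\Phi_u=\II_{\cO_u}\ (u\notin T),\qquad
\Phi_u=\nu_u^{-1}\II_{\cO_u^\times}\ (u\in T\smallsetminus\Sigma_p),\qquad
\widehat\Phi_w=\nu_w\II_{\cO_w^\times}\ (w\in\Sigma_p).\]
The integral of $\Phi_\nu\lambda$ over the finite ideles converges because $k\geq3$. By Tate's local functional equation it equals $\cK_T(\lambda)$. The integrand is invariant under $\widehat\cO_K^\times$, so
\begin{equation}\label{E:Tate}
[\cO_K^\times:\cO_F^\times]\,\cK_T(\lambda)=\sum_t\lambda(t)\sum_{\alpha\in K^\times/\cO_F^\times}\Phi_\nu(t\alpha)\,\alpha^{-k\Sigma}.
\end{equation}
Here $t$ runs over finite ideles representing the class group. We take them trivial at $N$, a high power of the product of the rational primes below $T$.

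We interpret the inner sum as the value of an Eisenstein series at a CM point. For each prime $v\mid N$ of $F$ choose a basis $e_1,e_2$ of $K\otimes F_v$. If $v\mid p$, take the idempotents of $K_w$ and $K_\wb$. At the prime below $u_0$, require that $e_1$ have zero component at $u_0$; this is automatic if $u_0\mid p$. Let $\mathfrak A\subset K$ be the $\cO_F$-lattice whose completion is $t^{-1}\cO_{K,v}$ at $v\nmid N$, is $\cO_ve_1+\cO_ve_2$ at $v\mid p$, and is $M\cO_ve_1+M^{-1}\cO_ve_2$ at the other $v$. Here $M$ is prime to $p$ and sufficiently divisible.

Then all the functions $\Phi_\nu(t\,\cdot)$ are invariant under the unipotent automorphisms of $\mathfrak A_v$ fixing $e_1$. At $p$ this holds because $\Phi_w$ is $\cO_w$-periodic and $\Phi_\wb$ is supported on $\cO_\wb$. The first basis vectors of the $\mathfrak A_v$ define a $\Gamma_{00}(N)$-structure $i$ on $X=\C^\Sigma/\mathfrak A$. For $N$ large, the invariance allows us to transport $\Phi_\nu(t\,\cdot)$ to any lattice in $F\otimes\C$ with the same polarization module and a $\Gamma_{00}(N)$-structure. The inner sum in \eqref{E:Tate} is thus the value at $(\mathfrak A,i)$ of the Hilbert modular form
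\[G_\nu=\sum_{x\neq0\bmod\cO_F^\times}\Phi_\nu(tx)\,\mathrm Nx^{-k}\]
of weight $k$ and level $\Gamma_{00}(N)$.

Consider the expansion of $G_\nu$ at a standard cusp. Its constant term is the sum over the line of $e_1$, which vanishes because $\Phi_{u_0}(0)=0$. Lipschitz's formula gives, as in \cite[\S3.2]{Ka},
\[G_\nu=c_k\sum_{\substack{(a,b)\bmod\cO_F^\times\\ab\gg0}}\Phi'_\nu(a,b)\operatorname{sgn}(\mathrm Na)\,\mathrm Na^{k-1}q^{ab}.\]
Here $c_k\neq0$ depends only on $F$ and $k$, and $\Phi'_\nu$ is the partial Fourier transform of $\Phi_\nu(t\,\cdot)$ along $e_1$. At $v\mid p$ this transform is $\nu_w\II_{\cO_w^\times}\otimes\Phi_\wb$, so only $p$-adic units $a$ occur. At the other primes it introduces only denominators prime to $p$ and roots of unity of order prime to $p$.

Let $\cW_0$ be the ring of algebraic numbers in $\cW$. We have shown that every coefficient of $c_k^{-1}G_\nu$ is the value at $\nu$ of an element of $\cW_0[G]$. By the $q$-expansion principle \cite[\S1.2]{Ka}, \cite[\S5]{DR}, a form on $\Gamma_{00}(N)$, for arbitrary $N$, is defined over any ring that contains the coefficients of one of its $q$-expansions. Hence $c_k^{-1}G_\nu=\sum_{\sigma\in G}\nu(\sigma)G_\sigma$ with each $G_\sigma$ defined over $\cW_0$.

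The abelian variety $\C^\Sigma/\cO_K$ has a model over $\cW_0$ with ordinary reduction, and its invariant differentials have an $\cO_F\otimes\cW_0$-basis $\Omega\,dz$ \cite[\S5.1]{Ka}. The same holds for $X$, with the same $\Omega$, because the two are related by isogenies of degree prime to $p$. The structure $i$ is defined over $\cW_0$, since $\cW_0$ is strictly henselian and $X[w^\infty]$ is of multiplicative type for $w\in\Sigma_p$. Therefore $\Omega^{-k\Sigma}G_\sigma(\mathfrak A,i)\in\cW_0$.

As $\lambda_\Sigma(t)$ is a $p$-adic unit, \eqref{E:Tate} shows that $\nu\mapsto C\cK_T(\lambda_\Sigma\nu)$ is given by an element of $\cW[G]$, with $C$ independent of $T$ and $G$. Pass to the limit over $G$ and twist by $\widehat\lambda_\Sigma^{-1}$.
\end{proof}

If $\lambda$ has type $(k,0)$ and is unramified at $v\notin\Sigma_p$, then $\widehat\lambda(\Fr_v)=\lambda(v)$. Hence, for $T\subset T'$ with $T$ as in the proposition,
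\begin{equation}\label{E:dist}
\text{the image of $\theta_{T'}$ in $\cW\ps{G_T}$ is }\ \theta_T\prod_{v\in T'\smallsetminus T}(1-[\Fr_v]).
\end{equation}
If $T$ contains all primes above $p$, then $\theta_T$ is $\mu_T$ times a constant independent of $T$. So it has the interpolation property of Theorem \ref{T:Katz} for all critical types. We write $\theta_T(\xi)$ for the image of $\theta_T$ under a character $\xi$ of $G_T$ with values in a complete local $\cO$-algebra.

\subsection{Proof of Theorem A}
Choose a prime $\mathfrak l\nmid\ff p$ of $K$ split over $F$, with $\chi(\mathfrak l)\neq1$ if $\chi\ne\one$. Let $T$ be the set of prime factors of $\mathfrak l\ff p$. The inertia groups $I_v\subset\Gamma$, $v\in\Sb$, span independent subspaces of $\Gamma\otimes\Q$, since they do so in $\Gamma^-\otimes\Q$. Choose a basis of $\Gamma\otimes\Q$ containing a basis of each, and use it as coordinates for $\eta$. Let $\mathrm{pr}_v$ be the operator on power series that sets the coordinates from $I_v$ equal to zero.

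For $J\subset V$, the character $\bchi$ modulo the $I_v$, $v\in J$, is unramified at $J$. Let $f_J$ be the value of $\theta_{T\smallsetminus J}$ on it. This is a power series in the remaining coordinates. We claim that $f_J$ has order at least $r-\#J$, and we argue by descending induction on $J$.

For non-empty $J'\subset V\smallsetminus J$, \eqref{E:dist} gives
\[\Bigl(\prod_{v\in J'}\mathrm{pr}_v\Bigr)f_J=f_{J\cup J'}\prod_{v\in J'}(1-[\Fr_v]),\]
which has order at least $r-\#J$ by induction. The series $\prod_{v\in V\smallsetminus J}(1-\mathrm{pr}_v)f_J$ also has order at least $r-\#J$, because each of its monomials involves a coordinate from every $I_v$ with $v\in V\smallsetminus J$. Expanding this product proves the claim.

Finally, $f_\emptyset$ is $(1-\chi(\mathfrak l)[\Fr_{\mathfrak l}])\cL_\Sigma(\chi)$ up to a unit at $P$, and the first factor has order $\dim\rH^0(K,\chi)$.\qed

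\section{Selmer complexes and $\sL$-invariants}
From now on $\chi\neq\one$ satisfies \eqref{Leo}.

\begin{lm}\label{L:reduce}
Suppose that the part of degree $r$ of $\cL_\Sigma(\chi)$ is $a\sR$ for a constant $a$. Then \eqref{E:main} holds, and $\cL_\Sigma^*(0,\chi)\neq0$ if and only if $a\ne0$.
\end{lm}
\begin{proof}
We have $\sR(\eta_\Sigma)=\det(\ord_vu_j)\prod_{v\in V}\eta_\Sigma(\Fr_v)\neq0$. Taking $\eta=\eta_\Sigma$ therefore gives
\[a\det(\ord_vu_j)=(-1)^r\cL^*_\Sigma(0,\chi)\prod_{v\in\Sb\smallsetminus V}(1-\chi(v)).\qedhere\]
\end{proof}

\subsection{Cohomological interpretation of the regulator}\label{SS:Selmer}
Put $\Lambda=\cO\ps\Gamma$, and let $S$ be a finite set of primes containing those dividing $\ff p$. For a finitely generated $\Lambda$-module $N$, on which $G_{K,S}$ acts through $\bchi$, consider the Selmer complex \cite{Ne}
\[C(N)=\operatorname{Cone}\Bigl(C^\bullet(G_{K,S},N)\to\bigoplus_{v\in\Sb}C^\bullet(G_{K_v},N)\Bigr)[-1].\]
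The complex $C(\Lambda)$ is perfect and $C(N)\simeq C(\Lambda)\otimes^{\mathbf L}N$. Take for $N$ the residue field. Then $\rH^0(C(N))=0$ because $\Sb\ne\emptyset$, and $\rH^3(C(N))=0$ by Poitou--Tate duality because $S\ne\Sb$. The global and the local Euler characteristics are both $-d$. Hence $C(\Lambda)$ is represented by a square matrix $A:\Lambda^s\to\Lambda^s$ in degrees $1$ and $2$. Put $\sD=\det A$.

\begin{lm}\label{L:det}
The leading term of $\sD$ is a non-zero constant multiple of $\sR$.
\end{lm}
\begin{proof}
Let $A_0=A\bmod P$, regarded as a matrix over $\Qb$. There is an exact sequence
\[0\to\bigoplus_{v\in V}\rH^0(K_v,\chi)\to\ker A_0\to\rH^1(G_{K,S},\chi)\xrightarrow{\rm loc}\bigoplus_{v\in\Sb}\rH^1(K_v,\chi)\to\operatorname{coker}A_0.\]
By \eqref{Leo}, no non-zero class in $\rH^1(K,\chi)$ is unramified at all of $\Sb$ \cite[Lemma 2.1]{BH}. So $\ker A_0$ has the basis $1_v\in\rH^0(K_v,\chi)$, $v\in V$.

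The Kummer class of $u_j$ in $\rH^1(K,\chi^{-1}(1))$ is locally trivial outside $\Sb$. By the reciprocity law, the local pairing with $u_j$ therefore kills the image of $\rm loc$. Extend it to a linear form $y_j$ on $\operatorname{coker}A_0$.

The derivative of $A$ in the direction $\eta$ induces a map $\beta_\eta:\ker A_0\to\operatorname{coker}A_0$. This is the connecting map attached to the deformation $\chi(1+\varepsilon\eta)$ of $\chi$, so it sends $1_v$ to the image of $\pm\eta|_{G_{K_v}}$. Thus, with a uniform sign,
\begin{equation}\label{E:Bock}
y_j(\beta_\eta1_v)=\pm\eta(\rec_vu_j).
\end{equation}
Since $\sR\neq0$, the $y_j$ form a basis of the dual of $\operatorname{coker}A_0$. The determinant of $A$ has order at least $r$, and its part of degree $r$ is a non-zero constant times $\det\beta_\eta$.
\end{proof}

Let $H_\infty=H(\mu_p)K_\infty$, and let $M_\Sigma$ be its maximal abelian pro-$p$ extension unramified outside $\Sigma_p$. Let $X_\Sigma$ be the base change of $\Gal(M_\Sigma/H_\infty)$ along $\bchi:\Z_p\ps{\Gal(H_\infty/K)}\to\Lambda$.

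\begin{lm}\label{L:Iw}
For every height one prime $\fh\subset P$, we have $\length(X_\Sigma)_\fh=\ord_\fh\sD$.
\end{lm}
\begin{proof}
It suffices to show that $\rH^1(C(N))_\fh\simeq\Hom_\Lambda(X_\Sigma,N)_\fh$ for $N=\Lambda/\fh^m$ and all $m$.

The cohomology of an abelian group acting on $N$ through $\bchi$ is killed by every $\bchi(\sigma)-1$. So after localization at $\fh$ it vanishes for $\Gal(H_\infty/K)$, because $\chi\neq\one$. It also vanishes for the decomposition group at $v\in\Sb$. Indeed $\eta_{\rm cyc}$ and $\eta_\Sigma$ are independent on that group, so the $\bchi(\sigma)-1$ do not all lie in $\fh$.

By inflation and restriction, $\rH^1(C(N))_\fh$ is therefore the localization of the module of equivariant homomorphisms $G_{H_\infty}\to N$ that are unramified outside $S$ and trivial above $\Sb$. Above $\Sb$, trivial is equivalent to unramified, since the completions of $H_\infty$ contain the unramified $\Z_p$-extension. Above $u\nmid p$, the restriction to inertia factors through $\Z_p(1)$. It is thus killed by $\bchi(\Fr_u)-\mathrm Nu^{-1}$, which is not in $P$.
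\end{proof}

\subsection{Proof of Theorem B in cases (i) and (ii)}
In case (ii), we use the theorem of Hsieh \cite{Hs}, whose proof was completed in \cite{BHTY}: if $p\nmid6D_Fh_K^-[H:K]$ and $\chi$ is unramified at $p$, then $\cL_\Sigma(\chi)$ divides the characteristic power series of $X_\Sigma$. By Lemma \ref{L:Iw}, $\cL_\Sigma(\chi)$ divides $\sD$ in $\cW\ps\Gamma_P$. The first has order at least $r$ by Theorem A, and the second has order $r$. So the quotient is a unit, and Lemmas \ref{L:det} and \ref{L:reduce} finish the proof.

In case (i), let $\mathcal U$ be the base change along $\bchi$ of the inverse limit of the semi-local principal units at $\fp$ in $K(\ff p^\infty)$. It is free of rank one at each height one prime in $P$. Let $z\in\mathcal U$ be the system of elliptic units attached to an auxiliary ideal $\mathfrak a\neq\cO_K$. The Coleman map is a $\Lambda$-linear map $\mathcal U\to\cW\ps\Gamma$. Up to a unit at $P$, it sends $z$ to $(\bchi(\Fr_{\mathfrak a})^{-1}-\mathrm N\mathfrak a)\cL_\Sigma(\chi)$ \cite[II.4.12, II.4.14]{dS}. The first factor is also a unit at $P$. Hence the characteristic power series of $\mathcal U/\Lambda z$ divides $\cL_\Sigma(\chi)$ at $P$.

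By Rubin's theorem \cite[Theorem 2.3.8 and \S3.3]{Ru}, the characteristic power series of $X_\Sigma$ divides that of $\mathcal U/\Lambda z$ at $P$. This is the version of his theorem with $p$ inverted. Its hypothesis holds for every one-dimensional representation, with no condition on $p$ or on the order of $\chi$. So $\sD$ divides $\cL_\Sigma(\chi)$ at $P$, and \eqref{E:main} follows from Lemmas \ref{L:det} and \ref{L:reduce}. The $p$-adic Kronecker limit formula (\cite[II.5.2]{dS}, \cite[\S3.3]{CH}) reads
\[\cL_\Sigma^*(0,\chi)=\frac{-1}{12w_\ff}\Bigl(1-\frac{\chi(\fp)^{-1}}p\Bigr)\log_\fp\mathfrak e_\chi,\]
and this is non-zero by the Baker--Brumer theorem. This proves case (i) and Corollary C.\qed

\section{The Rankin--Selberg convolutions with auxiliary primes}
For the rest of the proof we are in case (iii). Then $\chi$ is non-trivial on $G_{K(\mu_{p^\infty})}$: otherwise $\chi=\chi^c=\chi^{-1}$, and the quadratic extension $H$ would lie in $K(\mu_p)$. Write $\chi=\phi_1^c/\phi_1$ with $\phi_1$ of finite order \cite[Lemma 5.31]{Hi2}. Let $S_p$ be the set of primes of $F$ above $p$. Let $S_0$ be the set of the other primes of $F$ above which $K/\Q$ or $\phi_1$ ramifies.

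\subsection{Auxiliary variables}
Let $h_K$ be the class number and $w_K$ the number of roots of unity of $K$. For an idele $x$ of $K$, let $\alpha$ generate the ideal of $x^{h_K}$ and put $\beta(x)=(\alpha/\bar\alpha)^{w_K}$. This does not depend on $\alpha$. The numbers $\beta_v=\beta(\varpi_v)$, $v\in V$, are multiplicatively independent. So their Kummer map $G_{K(\mu_{p^\infty})}\to\Z_p^V$ has open image. The elements $\sigma\in G_{K(\mu_{p^\infty})}$ with
\begin{equation}\label{E:sigma}
\chi(\sigma)\neq1\quad\text{and}\quad\sigma|_{K_\infty}\neq1
\end{equation}
form a non-empty open set. We can therefore choose $\sigma_1,\dots,\sigma_r$ in this set with linearly independent images in $\Z_p^V$.

For each $n\geq1$ choose degree one primes $\fQ_{1,n},\dots,\fQ_{r,n}$ of $K$, lying over distinct primes of $F$ outside $S_p\cup S_0$, as follows. A Frobenius element at $\fQ_{i,n}$ is to agree with $\sigma_i$ on $H(\mu_{p^n},\beta_v^{1/p^n}:v\in V)$ and in $\Gamma/p^n\Gamma$. Let $Q_n$ be the set of primes of $F$ below them. For $\fQ=\fQ_{i,n}$, the power residue symbol is a surjection $\log_\fQ:\cO_\fQ^\times\to\Z/p^n$. The map
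\[x\mapsto\log_\fQ\bigl(\beta(x)(x_{\bar\fQ}/x_\fQ)^{h_Kw_K}\bigr)\]
is trivial on $K^\times\A_F^\times$ and on $K_v^\times$ for every non-split $v$. These $r$ maps and the projection to $\Gamma$ define
\[\ell_n:G_K\to\Gamma\times(\Z/p^n)^r.\]

Put $\widetilde\Gamma=\Gamma\times\Z_p^r$ and $\widetilde\Gamma^-=\Gamma^-\times\Z_p^r$. Let $R=\cO\ps{\widetilde\Gamma^-}$, with maximal ideal $\fm$, and let $R_n=\cO\ps{\Gamma^-\times(\Z/p^n)^r}$. Let $\bchi_n:G_K\to R_n^\times$ be the image of $\chi[\ell_n]$.

Fix a non-principal ultrafilter on the positive integers. Limits and the phrase \emph{almost all $n$} refer to it. Since each $R/\fm^j$ is finite, every sequence $a_n\in R_n$ has a limit in $R$. A sequence with coefficients in $\cW$ has a limit with coefficients in $\cW^*$, the inverse limit of the ultrapowers of the rings $\cW/p^j$. This is a complete discrete valuation ring containing $\cW$.

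Let $T_n$ consist of the primes of $K$ that divide $\ff p$ or lie above $Q_n$. Put
\[\widetilde\cL=\lim\theta_{T_n}(\chi[\ell_n])\in\cW^*\ps{\widetilde\Gamma},\qquad\cL_n^-=\theta_{T_n}(\bchi_n),\qquad\cL^-=\lim\cL_n^-.\]
The limit of $\ell_n\circ\rec_v$ is a homomorphism $K_v^\times\to\widetilde\Gamma$. So the definition of $\sR(\eta)$ makes sense for $\eta\in\Hom(\widetilde\Gamma,\Qb)$. Let $\sR^-$ be the restriction of this polynomial to $\Hom(\widetilde\Gamma^-,\Qb)$.

\begin{lm}\label{L:transfer}
We have $\sR^-\neq0$. If $\cL^-$ divides an element of $\cW^*\ps{\widetilde\Gamma^-}_P$ with leading term $\sR^-$, then Conjecture \ref{conj} holds for $\chi$.
\end{lm}
\begin{proof}
Let $D_v\subset\widetilde\Gamma\otimes\Q$ be the span of the image of $K_v^\times$. The local units at the primes of $V$ have independent images in $\Gamma^-\otimes\Q$, and trivial image in $\Z_p^r$. The uniformizers have independent images in $\Z_p^r$, by the choice of the $\sigma_i$. Hence
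\begin{equation}\label{E:indep}
\bigoplus_{v\in V}D_v\to\widetilde\Gamma^-\otimes\Q\quad\text{is injective, and }\dim D_v=[K_v:\Q_p]+1\geq2.
\end{equation}
A polynomial in the linear forms of $\bigoplus D_v$ is thus determined by its restriction to $\Hom(\widetilde\Gamma^-,\Qb)$. This applies to $\sR$, so $\sR^-\ne0$.

For $v\in V$, \eqref{E:dist} shows that $\theta_{T_n}(\chi[\ell_n])$ lies in the ideal generated by the elements $[\ell_n(\rec_vx)]-1$, where $x$ runs over a finite set of topological generators of $K_v^\times$. So the power series $\widetilde\cL$ lies in the ideal $(D_v)$. By \eqref{E:indep} it lies in the product of these ideals. It therefore has order at least $r$, and its part $\mathscr P$ of degree $r$ is a polynomial in $\bigoplus D_v$.

The assumed divisibility now forces $\mathscr P=a\sR$ with $a\neq0$ on $\Hom(\widetilde\Gamma^-,\Qb)$, and hence everywhere. By \eqref{E:dist}, the image of $\widetilde\cL$ in $\cW^*\ps\Gamma$ is $\cL_\Sigma(\chi)$ times a unit at $P$ and a limit of Euler factors above $Q_n$. These factors are units at $P$, because $\chi(\sigma_i)^{\pm1}\neq1$. Lemma \ref{L:reduce} applies.
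\end{proof}

\subsection{A family of CM forms}
Put $\phi_0=\phi_1\lambda_\Sigma^{-1}$ and $\lambda_0=\phi_0^c/\phi_0$. Then $\lambda_0$ has the critical type $(0,k)$, and $\widehat\lambda_0\chi^{-1}$ is a character of $\Gamma^-$. As $p$ is odd, we can define
\[\bphi_n=\widehat\phi_0\cdot(\widehat\lambda_0\bchi_n^{-1})^{1/2}:G_K\to R_n^\times,\qquad\text{so that }\ \bphi_n^c/\bphi_n=\bchi_n.\]
Let $\nu$ be a character of $\widetilde\Gamma^-/p^n$, viewed as a Hecke character through $\ell_n$. We write
\[\phi=\phi_0\nu,\qquad\lambda=\phi^c/\phi=\lambda_0\nu^{-2}.\]
The specialization $x_\nu:R_n\to\Qb$ given by $\widehat\lambda_0\chi^{-1}\nu^{-2}$ sends $\bphi_n$ to $\widehat\phi$ and $\bchi_n$ to $\widehat\lambda$.

Let $\cN_n$ be the set of $\nu$ such that $\lambda$ is ramified at all primes above $S_p\cup Q_n$ and $\lambda_w\neq1$ for all split $v\in S_0$. Let $\bar R_n$ be the image of $R_n$ in $\prod_{\nu\in\cN_n}\Qb$.

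\begin{lm}\label{L:dense}
For each $j$, the kernel of $R\to\bar R_n$ lies in $\fm^j$ for almost all $n$.
\end{lm}
\begin{proof}
If $\nu\notin\cN_n$, then $\nu$ takes a prescribed value on one of boundedly many elements, each with a non-zero limit in $\widetilde\Gamma^-$. For these we can take an inertia element at each prime of $S_p\cup Q_n$, and $\Fr_w$ for split $v\in S_0$. The latter has infinite order in $\Gamma^-$ because $\beta(\varpi_w)$ is not a root of unity. So there are $e_n\in R$ with $\lim e_n\neq0$ and $x_\nu(e_n)=0$ for all $\nu\notin\cN_n$.

If $f_n$ lies in the kernel of $R\to\bar R_n$, then every $x_\nu$ kills $e_nf_n$. Up to a fixed automorphism of $R$, this says that $e_nf_n$ maps to zero in $\cO[\widetilde\Gamma^-/p^n]$. Hence $\lim e_nf_n=0$, and so $\lim f_n=0$. As the $f_n$ are arbitrary, the lemma follows.
\end{proof}

Let $\mathbf e$ be the standard additive character of $\A_F/F$, and put
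\[\ba(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\qquad\bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\bs=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\]
Let $\mathbf f$ be a holomorphic automorphic form on $\GL_2(\A_F)$ of parallel weight $m$ with central character of finite order. Define its Fourier coefficients by
\[W_{\mathbf f}(\ba(y))=a(y_{\rm fin},\mathbf f)\,|y|^{m/2}e^{-2\pi\operatorname{Tr}y_\infty}\qquad(y_\infty\gg0),\]
where $W_{\mathbf f}$ is the Whittaker function. If the constant terms of $\mathbf f$ and $\mathbf f'$ vanish on the diagonal torus, then
\begin{equation}\label{E:product}
a(y,\mathbf f\mathbf f')=\sum_{\substack{\alpha+\alpha'=1\\\alpha,\alpha'\gg0}}a(\alpha y,\mathbf f)\,a(\alpha'y,\mathbf f').
\end{equation}

Let $\Pi$ be the unitary cuspidal representation of weight $k+1$ induced from $\phi|\cdot|_K^{k/2}$. Its central character $\omega$, and its components at the non-split places, do not depend on $n$ or $\nu$. Fix a finite order character $\psi\ne\psi^c$ of $\Gamma$, to be specified in \S\ref{SS:end}. Let $\Pi'$ be the cuspidal representation of weight one induced from $\psi$, let $\omega'$ be its central character, and put $\omega''=\omega/\omega'$. Put $S_n=S_p\cup S_0\cup Q_n$.

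We define a holomorphic form $g\in\Pi'$ by its local Whittaker functions $W_{g,v}$. We define a holomorphic Eisenstein series $E_\nu$ of weight $k$, absolutely convergent since $k\geq3$, by local sections $f_v$ with
\[f_v\Bigl(\begin{pmatrix}a&*\\0&b\end{pmatrix}x\Bigr)=\omega''(b)\,|a/b|^{k/2}f_v(x).\]
At finite places outside $S_n$ we take the normalized spherical vectors. For $v\in S_n$ the section $f_v$ is supported on the big cell, with $f_v(\bs\bn(x))=\int\varphi_v(t)\mathbf e(xt)\,dt$ for a Schwartz function $\varphi_v$. Its Whittaker function at $\ba(y)$ is then $\omega''(y)|y|^{1-k/2}\varphi_v(y)$. The choices are as follows.
\begin{itemize}
\item If $v\in S_n$ is split, $W_{g,v}(\ba(y))=\II_{\cO_v^\times}(y)$ and $\varphi_v=\omega''^{-1}\phi_\wb\II_{\cO_v^\times}$.
\item If $v\in S_0$ is not split, $W_{g,v}(\ba(y)\bs)=\II_{\cO_v^\times}(y)$, and $f_v(\bs\bn(x))$ is the characteristic function of a fixed small neighbourhood of $0$.
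\end{itemize}
We multiply the Eisenstein series by $L^{S_n}(k,\omega''^{-1})$. Its constant term vanishes on the torus, since $f_v(1)=\varphi_v(0)=0$ for $v\mid p$.

Up to constants independent of $n$ and $\nu$, the Fourier coefficients of $g$ and $E_\nu$ are products of local terms. Outside $S_n$ these terms lie in $\cO$. At non-split $v\in S_0$ they are fixed, $p$-adically bounded functions with values in $\cO[1/p]$. At split $v\in S_n$ they are $\II_{\cO_v^\times}$ and $\phi_\wb\II_{\cO_v^\times}$ respectively, and $\phi_\wb=\widehat\phi_\wb$ is the specialization of $\bphi_{n,\wb}$. Rescale $g$ and $E_\nu$ by fixed constants and put $\cG_\nu=gE_\nu$. By \eqref{E:product}, the family of cusp forms $\cG=(\cG_\nu)_{\nu\in\cN_n}$ then satisfies
\begin{equation}\label{E:integral}
a(y,\cG)\in\bar R_n\quad\text{for all }y.
\end{equation}

For $v\notin S_n$ we use the Hecke operator $\mathrm T_v$. For $v\in S_p\cup Q_n$ we use the operator $\mathrm U_v$ on forms whose coefficients are supported on $y_v\in\cO_v$. For $y_v\in\cO_v$ they are given by
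\begin{equation}\label{E:Hecke}
\begin{aligned}
a(y,\mathrm T_v\mathbf f)&=a(y\varpi_v,\mathbf f)+\omega(\varpi_v)\mathrm Nv^k\,a(y\varpi_v^{-1},\mathbf f),\\
a(y,\mathrm U_v\mathbf f)&=a(y\varpi_v,\mathbf f).
\end{aligned}
\end{equation}
They preserve a finite dimensional space containing $\cG_\nu$. Let $\cG_\nu^{\rm CM}$ be the generalized eigencomponent of $\cG_\nu$ that lies in $\Pi$ and has $\mathrm U_v$-eigenvalues $\phi_\wb(\varpi_v)$.

\subsection{The CM component}
Put $\boldsymbol\xi_1=\psi\bphi_n^{-1}$ and $\boldsymbol\xi_2=\psi^c\bphi_n^{-1}$. Their specializations $\xi_1,\xi_2$ have type $(k,0)$. Let $T_n'$ consist of the primes of $K$ above $S_p\cup Q_n$ and those where $\phi_1$ ramifies. Define
\[\cA_n=\prod_{i=1,2}\Bigl(\theta_{T_n'}(\boldsymbol\xi_i)\prod_{v\in S_0\text{ split}}L(0,\boldsymbol\xi_{i,\wb})^{-1}L(1,\boldsymbol\xi_{i,w}^{-1})^{-1}\Bigr)\in R_n\widehat\otimes\cW.\]

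\begin{prop}\label{P:RS}
Each $\cG_\nu^{\rm CM}$ is non-zero. There is a non-zero $C\in\cW$, independent of $n$, such that
\[\mathbf l(\cG^{\rm CM})\cdot\mathcal B_n\cdot\cL_n^-=C\,\cA_n\qquad\text{at every }\nu\in\cN_n,\]
for some $\mathcal B_n\in\bar R_n\otimes\cW$ and some $\bar R_n$-linear combination $\mathbf l$ of Fourier coefficients.
\end{prop}
\begin{proof}
The local calculation is modelled on the one in \cite[\S3.4]{CH}. In this proof, \emph{constant} means non-zero and independent of $n$ and $\nu$. We write $S=S_n$ and give $\cO_v^\times$ volume one.

\emph{The global formula.} Let $v\in S$. For $W$ in the Whittaker model of $\Pi_v$, and $W'$ in that of $\Pi_v^\vee$ with respect to $\mathbf e^{-1}$, put
\begin{align*}
\langle W,W'\rangle&=\int W(\ba(y))W'(\ba(y))\,d^\times y,\\
\Psi_v(W')&=\iint(W'W_{g,v})(\ba(y)\bs\bn(x))\,f_v(\bs\bn(x))\,|y|^{k/2-1}\,dx\,d^\times y.
\end{align*}
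The first is an invariant pairing and the second is the local Rankin--Selberg integral. Define $W_v^\natural$ by $\langle W_v^\natural,\cdot\rangle=\Psi_v$.

Pair $\cG_\nu$ with an arbitrary form in $\Pi^\vee$ and unfold \cite[\S19]{Ja}. Then compare with the factorization of the Petersson product \cite[Proposition 6]{Wa}. In both formulas the local term at $v\in S$ carries the volume factor $\zeta_v(2)/\zeta_v(1)$, so these factors cancel. The archimedean integrals are fixed non-zero Gamma values. It follows that the $\Pi$-component of $\cG_\nu$ has finite Whittaker function a constant times
\begin{equation}\label{E:global}
\frac{L^S(0,\xi_1)L^S(0,\xi_2)}{L^S(1,\tau_{K/F})L^S(1,\lambda)}\prod_{v\in S}W_v^\natural\prod_{v\notin S}W_v^\circ.
\end{equation}
Here $W_v^\circ$ is the normalized spherical vector and $\tau_{K/F}$ is the quadratic character of $K/F$. The numerator is $L^S(k/2,\Pi^\vee\times\Pi')$ and the denominator is $L^S(1,\Pi,\mathrm{Ad})$.

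\emph{Non-split $v\in S_0$.} Here $W_v^\natural$ is independent of $n$ and $\nu$. It is non-zero, as one sees by taking $W'(\ba(y)\bs)=\II_{\cO_v^\times}(y)$. Fix $y_v$ with $W_v^\natural(\ba(y_v))\neq0$.

\emph{Split $v\in S$.} Now $\Pi_v$ is the principal series attached to the distinct characters $\mu=\phi_\wb|\cdot|^{k/2}$ and $\mu'=\phi_w|\cdot|^{k/2}$, and $\mu'/\mu=\lambda_\wb$. For small $y$ we have
\[W(\ba(y))=\bigl(c(W)\mu(y)+c'(W)\mu'(y)\bigr)|y|^{1/2}.\]
We compute $c(W_v^\natural)$. Put $Z(s,W,\xi)=\int W(\ba(y))\xi(y)|y|^{s-1/2}d^\times y$. For a generic representation $\pi$, the local functional equation is
\[Z(1-s,\bs W,\omega_\pi^{-1}\xi^{-1})=\gamma(s,\pi\otimes\xi)Z(s,W,\xi).\]
Let $W_0'\in\Pi_v^\vee$ satisfy $W_0'(\ba(y))=\mu'^{-1}(y)|y|^{1/2}\II_{\cO_v}(y)$. Let $W'$ be a suitable multiple of its right translate by $\bs^{-1}\ba(\varpi_v^m)$. For $x$ in a given compact set and $m$ large,
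\[W'(\ba(y)\bs\bn(x))=\mu'^{-1}(y)|y|^{1/2}\,\II_{\varpi_v^{-m}\cO_v}(y).\]
For $m$ large the characteristic function can be dropped in the integrals below. By the invariance of the pairing under $\bs$,
\begin{align*}
\langle W,W'\rangle=Z(1,\bs W,\mu'^{-1})&=\lim_{s\to0}\gamma(s,\one)\gamma(s,\lambda_\wb)Z(s,W,\mu^{-1})\\
&=\epsilon(0,\one)\,\zeta_v(1)\,\gamma(0,\lambda_\wb)\,c(W).
\end{align*}
The inner integral in $\Psi_v(W')$ is
\[Z(0,\bs\bn(x)W_{g,v},\phi_w^{-1})=\frac{\omega'_v(-1)}{\gamma(0,\xi_{1,w})\gamma(0,\xi_{2,w})}\int_{\cO_v^\times}\mathbf e(xy)\,\omega'^{-1}\phi_w(y)\,d^\times y.\]
Integrating in $x$ replaces $\mathbf e(xy)$ by $\varphi_v(-y)$. Since $\omega'\omega''=\phi_w\phi_\wb$ on $\cO_v^\times$, the last integral becomes $\varphi_v(-1)$. Hence
\begin{equation}\label{E:local}
c(W_v^\natural)=\frac{C_v}{\zeta_v(1)\,\gamma(0,\lambda_\wb)\,\gamma(0,\xi_{1,w})\,\gamma(0,\xi_{2,w})},
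\end{equation}
where $C_v$ is a constant, equal to $1$ if $v\in Q_n$.

\emph{The functional $\mathbf l$.} For $v\in S_p\cup Q_n$, passing to $\cG_\nu^{\rm CM}$ replaces $W_v^\natural(\ba(y))$ by $c(W_v^\natural)\mu(y)|y|^{1/2}\II_{\cO_v}(y)$. At these places, and outside $S$, we evaluate the Fourier coefficient at $1$. At non-split $v\in S_0$ we evaluate it at $y_v$.

At split $v\in S_0$, let $z_v=\varpi_v$ if $\chi$ is unramified there, and otherwise let $z_v$ be a unit with $\chi_\wb(z_v)\ne1$. We use the combination
\[\phi_\wb(yz_v)^{-1}\bigl(a(yz_v)-\phi_w(z_v)a(y)\bigr),\]
with $y$ small enough for all $\nu\in\cN_n$. Its coefficients lie in $\bar R_n$, and its local value is $c(W_v^\natural)(1-\lambda_\wb(z_v))$. This defines $\mathbf l$.

\emph{Conclusion.} Let $S'$ be the set of split primes in $S$, and put
\[\cK'(\xi)=L^{S'}(0,\xi)\prod_{v\in S'}\gamma(0,\xi_w)^{-1}.\]
We have $\lambda^{-1}=\lambda^c$. So by the global functional equation, $\cK'(\lambda)$ is a constant times $L^S(1,\lambda)\prod_{v\in S'}\gamma(0,\lambda_\wb)$. Moreover $L^S(1,\tau_{K/F})\prod_{v\in S'}\zeta_v(1)$ is a constant. Thus \eqref{E:global} and \eqref{E:local} give
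\[\mathbf l(\cG_\nu^{\rm CM})=\text{constant}\cdot\frac{\cK'(\xi_1)\cK'(\xi_2)}{\cK'(\lambda)}\prod_{v\in S_0\text{ split}}(1-\lambda_\wb(z_v)).\]
Every factor here is finite and non-zero, so $\cG^{\rm CM}_\nu\neq0$.

It remains to compare $\cK'(\xi)$, for $\xi\in\{\xi_1,\xi_2,\lambda\}$, with the values of $\theta_{T_n'}$ and $\theta_{T_n}$. At $v\mid p$ the additive characters may differ, which contributes a constant times a unit of $\bar R_n$. At $v\in Q_n$ the character $\xi_w$ is ramified, so $\gamma(0,\xi_w)$ is a Gauss sum. It is the specialization of an element of the local ring $\bar R_n\otimes\cW$, and that element is a unit because the Gauss sum is a $p$-adic unit. At split $v\in S_0$ the extra factor is
\[\epsilon(0,\xi_w)^{-1}L(0,\xi_\wb)^{-1}L(1,\xi_w^{-1})^{-1}.\]
Here the $\epsilon$-factor is a constant times a unit of $\bar R_n$. For $\xi=\xi_i$ the two $L$-factors are included in $\cA_n$. For $\xi=\lambda$, the factor $L(0,\lambda_\wb)^{-1}$ equals $1-\lambda_\wb(z_v)$ up to a constant, and so cancels. The factors $L(1,\lambda_w^{-1})^{-1}$ and all the units are absorbed into $\mathcal B_n$.
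\end{proof}

\section{CM congruences and Galois cohomology classes}
\subsection{The Hecke algebra}
Consider the $\bar R_n$-module generated by $\cG$ under the operators \eqref{E:Hecke}. By \eqref{E:integral} its elements have Fourier coefficients in $\bar R_n$. So this module, and the $\bar R_n$-algebra that the operators generate on it, are finite over $\cO$. Since $\cG_\nu^{\rm CM}\ne0$, the CM eigenvalues define a homomorphism from that algebra to $\bar R_n$. Let $\bT_n$ be the local factor through which it factors, and write
\[\vartheta_n:\bT_n\to\bar R_n,\qquad I_n=\ker\vartheta_n,\qquad Y_n=I_n/I_n^2.\]
The $\mathrm U_v$ are units in $\bT_n$.

The algebra $\bT_n$ acts semisimply. To see this, let $v\in S_p\cup Q_n$. The form $\cG_\nu$ transforms under $\ba(\cO_v^\times)$ by $\phi_\wb$. A vector whose Kirillov function has compact support is killed by a power of $\mathrm U_v$. So in each local representation, the vectors on which $\mathrm U_v$ is invertible inject into the Jacquet module. On $\cO_v^\times$ we have $\omega=\phi_w\phi_\wb$ and $\phi_w\ne\phi_\wb$. Hence the $\phi_\wb$-part of the Jacquet module has dimension at most one, and it is non-zero only for principal series.

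Thus $\bT_n$ embeds in a product of fields indexed by cuspidal eigenforms $\mathbf f$. Define $\alpha_v:G_{K_\wb}\to\bT_n^\times$ by $\alpha_v(\rec\varpi_v)=\mathrm U_v$ and $\alpha_v=\bphi_n$ on inertia. Each $\mathbf f$ has a Galois representation $\rho_{\mathbf f}$ of $G_{F,S_n}$ with $\tr\rho_{\mathbf f}(\Fr_v)=\mathrm T_v$ and determinant $\det\Ind\widehat\phi_0$. For $v\in S_p\cup Q_n$, its restriction to $G_{F_v}=G_{K_\wb}$ has a stable line with character $\alpha_v$. See \cite{Ca1,Ta} for $v\nmid p$, and \cite{Wi,Hi1} for $v\mid p$, where $\mathbf f$ is nearly ordinary.

So we obtain a continuous pseudo-character $\sT:G_{F,S_n}\to\bT_n$ of dimension two, with determinant in $\cO^\times$. Extend it linearly to the group ring, and put $\alpha'_v=\det\cdot\,\alpha_v^{-1}$. Then
\begin{equation}\label{E:ord}
\sT\bigl(\sigma\,(\tau-\alpha_v(\tau))\,(\tau'-\alpha'_v(\tau'))\bigr)=0\qquad(\sigma\in G_F,\ \tau,\tau'\in G_{K_\wb}).
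\end{equation}

\begin{lm}\label{L:Hecke}
The number of generators of the $\bar R_n$-algebra $\bT_n$, and hence of the module $Y_n$, is bounded independently of $n$. Moreover
\[C\cA_n\cdot\Fitt_{\bar R_n}(Y_n)\subset\cL_n^-\cdot(\bar R_n\otimes\cW).\]
\end{lm}
\begin{proof}
Let $H_0$ be the field cut out by the reduction of $\Ind\widehat\phi_0$. The image of $G_{H_0}$ under $\prod\rho_{\mathbf f}$ is a pro-$p$ group unramified outside $S_n$. By class field theory, its number of topological generators is bounded in terms of $H_0$ and $\#S_n$. So the image of $G_F$ has boundedly many topological generators $\tau_1,\dots,\tau_m$. By the Cayley--Hamilton identity and its polarization, $\bT_n$ is generated by the $\mathrm U_v$ and the elements $\sT(\tau_{i_1}\cdots\tau_{i_l})$ with $i_1<\dots<i_l$.

For the second assertion, use the standard inclusion
\[\Fitt_{\bar R_n}(Y_n)=\vartheta_n(\Fitt_{\bT_n}I_n)\subset\vartheta_n(\operatorname{Ann}I_n).\]
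If $t\in\operatorname{Ann}I_n$, then $t\cG=\vartheta_n(t)\cG^{\rm CM}$. Hence $\vartheta_n(t)\,\mathbf l(\cG^{\rm CM})\in\bar R_n$, and Proposition \ref{P:RS} applies.
\end{proof}

Let $Y$ be the inverse limit over $j$ of the ultraproducts of the modules $Y_n/\fm^jY_n$. It is a finitely generated $R$-module, and $Y/\fm^jY\simeq Y_n/\fm^jY_n$ for almost all $n$. Put $\cA=\lim\cA_n$. Fitting ideals commute with base change. So Lemmas \ref{L:dense} and \ref{L:Hecke} give the following inclusion modulo every $\fm^j$, and Krull's intersection theorem gives it exactly:
\begin{equation}\label{E:Fitt}
C\cA\cdot\Fitt_R(Y)\subset\cL^-\cdot\cW^*\ps{\widetilde\Gamma^-}.
\end{equation}

\subsection{Construction of cohomology classes}
Let $C_n$ be the complex of \S\ref{SS:Selmer} formed with $\bchi_n$ and the primes above $S_n$. It is represented by a square matrix $A_n$ over $R_n$ of size $\dim\rH^1(C_n(R/\fm))$. This size is bounded, so it equals a fixed $s$ for almost all $n$. Put $A^-=\lim A_n$ and $\sD^-=\det A^-$. For a finite $R$-module $N$, we have $\rH^1(C_n(N))=\ker(A^-|N^s)$ for almost all $n$.

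\begin{lm}\label{L:det2}
The leading term of $\sD^-$ is a non-zero constant multiple of $\sR^-$.
\end{lm}
\begin{proof}
We repeat the proof of Lemma \ref{L:det} with coefficients in $\cO/p^n$. If $\fQ$ lies above $Q_n$, then $\mathrm N\fQ\equiv1\bmod p^n$ and $\chi(\fQ)\neq1$. So the local cohomology of $\chi$ and of $\chi^{-1}(1)$ at $\fQ$ is killed by a fixed power of $p$.

This has two consequences. First, adding $Q_n$ to the set of primes changes $\rH^1(C(\cO/p^n))$ by a group of bounded exponent. Hence $A^-\bmod P$ has corank $r$. Second, a fixed non-zero multiple of $u_j$ is locally trivial modulo $p^n$ at the primes above $S_n$ outside $\Sb$. As $\cO/p^n$ is self-injective, this multiple defines a linear form $y_j$ on $\rH^2(C_n(\cO/p^n))$ as before.

Formula \eqref{E:Bock} holds modulo $p^n$ for this multiple and all $\eta:\widetilde\Gamma^-\to\cO$. In the limit we obtain $r$ vectors in the kernel of $A^-\bmod P$ and $r$ linear forms on its cokernel that satisfy \eqref{E:Bock}. They are bases because $\sR^-\neq0$, and the lemma follows.
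\end{proof}

\begin{prop}\label{P:Ribet}
For every height one prime $\fh\subset P$ of $R$, we have $\length Y_\fh\leq\ord_\fh\sD^-$.
\end{prop}
\begin{proof}
Let $N=R/\fh^m$ and $B=N_\fh$. Then $B$ is an Artinian local $\Q$-algebra, and $N\subset B$ because $\fh$ is principal. It suffices to bound the length of $\Hom_R(Y,N)_\fh$ by $\ord_\fh\sD^-$ for every $m$.

We denote ultraproducts over $n$ by a star, as in $G_F^*$, $G_K^*$ and $\bT^*$. Let $\bphi,\bchi:G_K^*\to R^\times$ now denote the limits of $\bphi_n$ and $\bchi_n$. Call a function $G_K^*\to N$ \emph{admissible} if modulo each $\fm^j$ it is a limit of continuous functions on the groups $G_{K,S_n}$. An identity between admissible functions holds modulo $\fm^j$ at almost all levels $n$.

\emph{Step 1: a first order deformation.} Let $\vartheta:\bT^*\to R$ be the limit of the $\vartheta_n$. Let $\partial:\bT^*\to Y$ be the limit of the derivations $t\mapsto t-\vartheta_n(t)$. By the proof of Lemma \ref{L:Hecke}, $Y$ is generated by the elements $\partial\sT(\sigma)$ and $\partial\mathrm U_v$. Each $\delta\in\Hom_R(Y,N)$ gives a ring homomorphism
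\[\vartheta+\varepsilon\,\delta\partial:\bT^*\to B[\varepsilon],\qquad\varepsilon^2=0.\]
It carries $\sT$ to a pseudo-character lifting the trace of $\rho=\Ind\bphi$. The representation $\rho$ is absolutely irreducible modulo $\fh$, because $\chi\neq\one$. Over a henselian local ring, such a pseudo-character is the trace of a representation, unique up to conjugation \cite{Ny,Ro,Ca2}. Write this representation as $\widetilde\rho=(1+\varepsilon\kappa)\rho$. Then $\kappa$ is a cocycle, of trace zero because the determinant is constant, and its class depends linearly on $\delta$.

Take a basis $e_1,e_2$ in which $\rho|_{G_K^*}=\bphi\oplus\bphi^c$. On $G_K^*$, the entry $\kappa_{11}=-\kappa_{22}$ is a homomorphism which changes sign under conjugation by $c$. The entry $\kappa_{21}$ is a cocycle for $\bchi$, and the class of $\kappa_{12}$ is its conjugate.

Choose $\tau_1,\dots,\tau_4$ such that the $\rho(\tau_i)$ form a basis of $\mathrm M_2(B)$. The trace pairing expresses the entries of $\kappa(\sigma)\rho(\sigma)$ as fixed $B$-linear combinations of the $\delta\partial\sT(\sigma\tau_i)$ and the entries of $\rho(\sigma)$. So the entries of $\kappa$ become admissible after multiplication by an element of $R\smallsetminus\fh$.

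\emph{Step 2: the local conditions.} Let $v$ be a prime in $S_p$, or one of the $r$ sequences of primes in the $Q_n$. Let $G_v^*$ be the ultraproduct of the groups $G_{K_\wb}$. There is $\tau'\in G_v^*$ with $\bchi(\tau')\not\equiv1\bmod\fh$. This is clear if $\chi(\wb)\ne1$. Otherwise $\wb\in V$, and it follows from \eqref{E:indep}.

Let $\widetilde\alpha_v,\widetilde\alpha'_v$ be the images of $\alpha_v,\alpha_v'$ in $B[\varepsilon]$. By \eqref{E:ord}, the group $G_v^*$ acts on $(\widetilde\rho(\tau')-\widetilde\alpha'_v(\tau'))e_1$ through $\widetilde\alpha_v$. This vector is a unit multiple of $e_1+\varepsilon t_ve_2$ for some $t_v\in B$. Hence
\begin{equation}\label{E:loc}
\kappa_{21}(\tau)=(1-\bchi(\tau))\,t_v,\qquad\kappa_{11}(\tau)=\bphi(\tau)^{-1}\delta\partial\alpha_v(\tau)\qquad(\tau\in G_v^*).
\end{equation}
On inertia $\alpha_v$ takes values in $\bar R_n$, so $\kappa_{11}$ vanishes there. By conjugation it also vanishes on inertia at $w$.

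An admissible multiple of $\kappa_{11}$ is therefore, modulo each $\fm^j$, a limit of homomorphisms unramified outside $S_0$. The maximal abelian $p$-extension of $K$ unramified outside $S_0$ is finite, and $p$ is invertible in $B$. So $\kappa_{11}=0$ on $G_K^*$.

If in addition $\kappa_{21}$ is a coboundary, then so is $\kappa$. In that case $\delta\partial\sT=0$, and $\delta\partial\mathrm U_v=0$ by \eqref{E:loc}, so $\delta=0$. Thus $\delta\mapsto[\kappa_{21}]$ gives an injection
\[\Hom_R(Y,N)_\fh\hookrightarrow\rH^1(G_K^*,B(\bchi)).\]

\emph{Step 3: the bound.} Let $Z$ be the module of pairs $(b,(t_v)_{v\in S_p})$, where $b:G_K^*\to N$ is an admissible cocycle, $t_v\in N$, and $b=(1-\bchi)t_v$ on $G_v^*$. By \eqref{E:loc}, the image of the above injection lies in the image of $Z_\fh$.

Modulo $\fm^j$, a pair in $Z$ defines a class in $\rH^1(C_n(N/\fm^jN))$ for almost all $n$. This gives a linear map $Z\to\ker(A^-|N^s)$. If a pair maps to zero, then $b$ vanishes on the kernel of $\bchi$. Its class in $\rH^1(G_K^*,B(\bchi))$ is then zero, because some $\bchi(\sigma)-1$ is a unit in $B$. So the image of $Z_\fh$ has length at most that of $\ker(A^-|B^s)$, which is at most $\ord_\fh\sD^-$.
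\end{proof}

\subsection{Proof of Theorem B in case (iii)}\label{SS:end}
We first choose $\psi$ so that $\cA\notin P$. The character $\phi_P=\bphi_n\bmod P$ is independent of $n$, and is the product of $\phi_1$ and a character of $\Gamma$. Let $T'$ be the set of primes dividing $p$ or the conductor of $\phi_1$. By \eqref{E:dist}, $\cA\bmod P$ is the product of
\[\theta_{T'}(\psi\phi_P^{-1}),\qquad\theta_{T'}(\psi^c\phi_P^{-1}),\]
and finitely many factors $1-a\psi(\gamma)$, with $a$ and $\gamma\in\Gamma$ independent of $\psi$. Each such $\gamma$ is non-trivial: this is clear for the factors from $S_0$, and it follows from \eqref{E:sigma} for those from $Q_n$.

Each factor, as a function of $\psi$, is given by a non-zero element of $\cW\ps\Gamma$. For the first two this holds because $\cK_{T'}(\phi_0^{-1})\neq0$, by absolute convergence. Characters of finite order are Zariski dense. So there is such a character $\psi\ne\psi^c$ with $\cA\notin P$.

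In the factorial ring $R_P$, write $\Fitt_R(Y)_P=D\cdot\mathfrak b$, where $\mathfrak b$ lies in no prime of height one. By Proposition \ref{P:Ribet}, $D$ divides $\sD^-$. The ring $\cW^*\ps{\widetilde\Gamma^-}_P$ is factorial and flat over $R_P$, so $\mathfrak b$ lies in no prime of height one there either. Hence \eqref{E:Fitt} shows that $\cL^-$ divides $D$, and therefore $\sD^-$. Lemmas \ref{L:det2} and \ref{L:transfer} complete the proof.\qed

\subsection{General characters at the remaining primes}
Let $\chi$ now be any ray class character of conductor prime to $p$. Its restriction to $\A_F^\times$ cuts out a totally real cyclic extension $F'/F$, unramified at $p$. Put $K'=KF'$, and let $\Sigma'$ be the CM type induced by $\Sigma$. Then $\chi'=\chi\circ\mathrm N_{K'/K}$ is a ring class character of $K'$.

\begin{cor}\label{C:general}
Suppose that $\chi'$ satisfies \eqref{Leo} and is non-trivial on $G_{K'(\mu_p)}$. Then $\cL^*_\Sigma(0,\chi)\neq0$, so $\cL_\Sigma(\chi)$ has order exactly $r$.
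\end{cor}
\begin{proof}
Let $\xi$ run over the characters of $\Gal(K'/K)$. No $\chi\xi$ is trivial. Comparing values at characters of type $(k,0)$, by the inductivity of $L$- and $\gamma$-factors, shows that $L_{\Sigma'}(s,\chi',\eta_{\Sigma'})$ is a unit times $\prod_\xi L_\Sigma(s,\chi\xi,\eta_\Sigma)$. By Theorem B(iii), this product has order $r(\chi')=\sum_\xi r(\chi\xi)$. By Theorem A, each factor then has order exactly $r(\chi\xi)$.
\end{proof}

The same comparison gives the product over $\xi$ of the identities \eqref{E:main}. We do not know how to separate the factors.

\end{document}
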